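# Near-Optimal Supercritical Trade-offs for Monotone Circuits, Cutting Planes, and Resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that small monotone circuits may admit almost no parallelization. For every $\varepsilon>0$ there is a $\delta>0$ such that, for every size bound $N\le S\le 2^{N^\delta}$, some $N$-variate function has monotone circuits of size $S$ but requires size $2^{N^{2\delta}}$ in depth $S^{1-\varepsilon}$. Earlier supercritical trade-offs gave either a small increase in size, or an exponential increase from a quasi-polynomial upper bound at depth $S^{o(1)}$. The same trade-off holds for cutting planes. For resolution, we give formulas of size $N$ with refutations of size $S$ for which depth $\Omega(S/N)$ is needed to get below size $2^{\Omega(N/\log S)}$.

All results come from one 3-CNF formula, which claims that a potential function on an expander has no local maximum. It is refutable in width $k+2$, yet refutations of width $W$ need depth $(\Omega(N/kW))^k$.

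## 1 Introduction

Every monotone function of $N$ variables has a monotone circuit of depth $O(N)$, and every unsatisfiable CNF formula over $N$ variables has a resolution refutation of depth $N$. These shallow circuits and proofs can be exponentially large. A *supercritical* trade-off [BBI16, Raz16] shows that insisting on small size can push the depth above such worst-case bounds. Following [dRFJNP25], a trade-off for proofs is *truly* supercritical if the depth exceeds even the size of the formula.

Such trade-offs are now known to exist, and this paper asks how strong they can be. A circuit or proof of size $S$ has depth at most $S$. The extreme possibility is therefore that any substantial improvement on this trivial bound costs exponential size. We prove that this happens.

### 1.1 Supercritical Trade-offs in Circuit Complexity

Supercritical trade-offs for monotone circuits were conjectured in [GGKS20, FGI+21, FPR22]. They were first proved, independently, by de Rezende, Fleming, Janett, Nordström and Pang [dRFJNP25] and by Göös, Maystre, Risse and Sokolov [GMRS25]. To our knowledge, these two incomparable results are the best known.

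| | Size upper bound $S$ | Depth restriction | Resulting size lower bound |
|---|---|---|---|
| [dRFJNP25] | $\mathrm{poly}(N)$ | $N^{2.4}$ | $S^{1.4}$ |
| [dRFJNP25] | quasi-polynomial | $N^{O(1)}$ | $S\cdot\exp((\log N)^{1.9})$ |
| [GMRS25] | $N^{O(\log N)}$ | $N^{O(1)}$ | $\exp(N^{\Omega(1)})$ |
| This paper | any $N\le S\le 2^{N^\delta}$ | $S^{1-\varepsilon}$ | $2^{N^{2\delta}}$ |

Göös et al. point out that the conjectures ask for the blow-up already at depth $S^{\Omega(1)}$, and they leave this sharpening of their theorem open. Our main result provides it, with an exponent arbitrarily close to the optimal value $1$.

**Theorem 1.1 (Monotone circuit trade-offs).**

1. *For every $\varepsilon>0$ there is a $\delta>0$ such that the following holds for all large $N$ and all $S$ with $N\le S\le 2^{N^\delta}$. Some $N$-variate function has a monotone circuit of size at most $S$, but every monotone real circuit for it of depth at most $S^{1-\varepsilon}$ has size at least $2^{N^{2\delta}}$.*
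2. *For all $0<\gamma<1/3$ and $0<\theta<\frac{1-3\gamma}{1-2\gamma}$ there is an $\eta\in(0,\gamma)$ such that the following holds for all large $N$ and all $S$ with $N^{1/\eta}\le S\le 2^{N^\eta}$. Some $N$-variate function has a monotone circuit of size at most $S$, but every monotone real circuit for it of depth at most $S^{\theta}$ has size at least $2^{N^{\gamma}}$.*

For example, there are functions with monotone circuits of size $N^{100}$ that need size $\exp(N^{\Omega(1)})$ in depth $N^{99.9}$. There are also functions with monotone circuits of polynomial size $S$ that need size $2^{N^{1/4}}$ in depth $S^{0.49}$.

### 1.2 Supercritical Trade-offs in Proof Complexity

The next two theorems measure everything against formula size, so they are truly supercritical.

**Theorem 1.2 (Cutting planes trade-offs).** *Both parts of Theorem 1.1 hold with the function replaced by a 3-CNF formula of size at most $N$, the upper bound stated for resolution refutations, and the lower bound stated for semantic cutting planes refutations.*

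For resolution, depth and size can be brought close to their limits at the same time.

**Theorem 1.3 (Resolution size-depth trade-offs).** *There is a $c>0$ such that the following holds for all large $N$ and all $S$ with $N^2\le S\le 2^{\sqrt N}$. Some 5-CNF formula of size at most $N$ has a resolution refutation of size at most $S$, but every resolution refutation of it of depth at most $cS/N$ has size at least $2^{cN/\log S}$.*

When $S$ is polynomial, the lower bound is $2^{\Omega(N/\log N)}$, while size $2^{O(N)}$ always suffices in depth $N$. We also obtain a form of Razborov's doubly exponential trade-off [Raz16] that holds in terms of formula size.

**Theorem 1.4 (Width-size trade-offs).** *There is a $c>0$ such that the following holds for all positive integers $k,W,N$ with $kW\le cN$. Some 6-CNF formula of size at most $N$ is refutable in width $2k+6$, but every treelike resolution refutation of it of width at most $W$ has size at least $2^{(cN/(kW))^k}$.*

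The common source of these results is a trade-off between width and depth.

**Theorem 1.5 (Width-depth trade-offs).** *There is a $c>0$ such that the following holds for all positive integers $k,W,N$ with $kW\le cN$. Some 3-CNF formula of size at most $N$ is refutable in width $k+2$, but every resolution refutation of it of width at most $W$ has depth at least $(cN/(kW))^k$.*

For constant $k$ and $W$ the bound is $\Omega(N^k)$. This is nearly tight, since there are only $O(N^{k+2})$ clauses of width at most $k+2$. The bound is still $\Omega(N^{\varepsilon k})$ when $W=N^{1-\varepsilon}$.

### 1.3 Techniques

Our formula assigns a potential in $\{0,\dots,q^k-1\}$ to each vertex of an $n$-vertex expander, and claims that every vertex has a neighbour of higher potential. Potentials are written with $k$ digits in base $q$, so the formula has size only $O(nkq)$.

A prover can refute the claim by hill climbing. She remembers one vertex and one variable for each digit, and reaches a contradiction within $q^k$ moves.

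A prover who remembers only a small fraction of the vertices cannot do much better. The adversary leaves a large connected part of the graph undefined, and gives each newly exposed vertex the current time as its potential. When the prover returns to a vertex that the adversary has released, it receives a new and higher value. The adversary runs out of values only after $\Omega(q^k)$ queries.

To pass to circuits, we compose the formula with an indexing gadget of size $m$. The upper bound becomes roughly $(qm)^k$, and the depth lower bound stays roughly $q^k$. It is therefore important that $m$ can be about $n\log N$, which may be far below the number of variables. Taking $q$ much larger than $m$ gives the exponent $1-\varepsilon$.

### 1.4 Related Work

The width-depth trade-off of [dRFJNP25] uses compressed Tseitin formulas, and applies only below twice the width of the upper bound. The bracket formulas of [GMRS25] are refutable in width $O(\log N)$ and need depth $N^{\Omega(\log N/\log W)}$ in width $W$. Theorem 1.5 improves on both. Berkholz [Ber12] earlier proved a trade-off that holds at the minimum width. The trade-offs of [Raz16, FPR22, BT26] are robust, but are supercritical only in the number of variables. Truly supercritical width-size trade-offs for treelike resolution appear in [BLV24, dRFJNP25].

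Several of our ingredients are known. Keeping a large component undecided is a classical adversary strategy for local search [LTT89], and related arguments give lower bounds for ordering principles on expanders [GL10]. Base-$q$ representations are used for a trade-off by Buss and Thapen [BT26]. What is new here is the use of a local search formula with far more potential values than clauses, together with its analysis under bounded memory.

We claim no novelty for the lifting methods. Sections 5 and 6 adapt arguments from [Urq11, Raz16, dRFJNP25] and from [dRGN+21], respectively. Section 7 follows [GGKS20, LMM+22] and uses the predense sets and secured rows of [dRFJNP25]. DAG-like lifting with small gadgets over non-binary alphabets is due to de Rezende and Vinyals [dRV25], whose $\exp(N^{1/3-\varepsilon})$ bound for a function in P has the same exponent as Theorem 1.1(2). We give a full proof because we need to track depth.

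We do not improve the Weisfeiler–Leman results of [dRFJNP25].

### 1.5 Organisation of This Paper

Section 2 states the technical results and derives the theorems above from them. Section 3 defines and refutes the formula, and Section 4 gives the adversary strategy. Sections 5–7 prove the lifting results, and Section 8 lists open problems.

## 2 Preliminaries and Proof Overview

Logarithms are base 2, and $[n]=\{1,\dots,n\}$. The *density* of a subset of a finite set is the fraction of the elements it contains.

### 2.1 Resolution and the Prover–Adversary Game

The *size* $|F|$ of a CNF formula $F$ is its number of literal occurrences. Clauses of $F$ are called *axioms*. A resolution refutation derives the empty clause from the axioms by weakening and by the rule that infers $C\lor D$ from $C\lor z$ and $D\lor\bar z$. Its *size* is the number of clauses, its *width* is the largest number of literals in a clause, and its *depth* is the length of a longest path in its DAG. It is *treelike* if this DAG is a tree. Weakening can be eliminated without increasing any of these measures.

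We use the game of [Pud00, AD08], counting the number of queries.

**Definition 2.1 (Prover–Adversary game).** Let the variables of $F$ be partitioned into *blocks*, which are singletons unless stated otherwise. The state of the game is a partial assignment, called the *record*, which is initially empty. Prover may erase values at any time. She may also *query* an unassigned variable, in which case Adversary adds a value for it to the record.

Prover has *memory $w$* if the record never touches more than $w$ blocks. Adversary *survives $r$ queries against memory $w$* if he has a strategy under which no record that such a Prover reaches within $r$ queries falsifies an axiom.

A strategy that survives for some partition also survives for the partition into singletons.

**Fact 2.2.** *If Adversary survives $r$ queries against memory $w+1$, then every resolution refutation whose clauses each touch at most $w$ blocks has depth greater than $r$.*

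*Proof.* Prover walks from the empty clause to an axiom, keeping as her record the minimal assignment that falsifies the current clause. At a resolution step she queries the resolved variable and moves to the falsified premise. ∎

### 2.2 Supercritical Width-Depth Trade-off for Resolution

The following theorem is proved in Sections 3 and 4.

**Theorem 2.3 (Width-depth trade-offs, general).** *There are constants $c_0\in(0,1)$ and $n_0\ge 9/c_0$ such that the following holds for all integers $k\ge1$ and $q\ge2$ and all even $n\ge n_0$. There is a 3-CNF formula $F_{n,k,q}$ of size $\Theta(nkq)$, with variables partitioned into $n$ blocks and each axiom touching at most two blocks, such that:*

- *(a) it has a resolution refutation of size $O(nkq^k)$ and width $k+2$ in which each inference involves at most two blocks;*
- *(b) Adversary survives $c_0q^k$ queries against memory $c_0n$.*

Here and below, the constants hidden in asymptotic notation do not depend on $n$, $k$ or $q$.

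*Proof of Theorem 1.5.* Let $n$ be the least even integer that is at least $n_0$ and at least $(W+1)/c_0$, so that $n=\Theta(W)$. If $c$ is small enough, we can choose $q\ge2$ with $q=\Theta(N/(kW))$ and $|F_{n,k,q}|\le N$. By Fact 2.2, refutations of width at most $W$ have depth greater than $c_0q^k\ge(c_0q)^k$. ∎

### 2.3 Lifting and Supercritical Trade-offs for Resolution

The next two lemmas are proved in Sections 5 and 6.

**Lemma 2.4 (Lifting for treelike resolution).** *For every 3-CNF formula $F$ there is a 6-CNF formula $F^\oplus$ of size $O(|F|)$ such that:*

- *(a) if $F$ is refutable in width $w$, then $F^\oplus$ is refutable in width $2w+2$;*
- *(b) if Adversary survives $r$ queries on $F$ against memory $W+1$, then every treelike refutation of $F^\oplus$ of width at most $W$ has size greater than $2^r$.*

Theorem 1.4 follows by applying this lemma to $F_{n,k,q}$. We choose $n$ and $q$ as in the proof of Theorem 1.5, with $q$ smaller by a constant factor.

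**Lemma 2.5 (Lifting for resolution).** *For every 3-CNF formula $F$ whose axioms each touch at most two blocks, there is a 5-CNF formula $F^{\rm sel}$ of size $O(|F|)$ such that:*

- *(a) if $F$ has a refutation of size $s$ in which each inference involves at most two blocks, then $F^{\rm sel}$ has a refutation of size $O(s)$;*
- *(b) if Adversary survives $r$ queries on $F$ against memory $w$, where $w$ is a positive integer, then every refutation of $F^{\rm sel}$ of depth at most $r$ has size at least $(4/3)^w$.*

*Proof of Theorem 1.3.* For some constant $c_1$, the formula $F_{n,k,2}^{\rm sel}$ has size at most $c_1nk$ and a refutation of size at most $c_1nk2^k$. Set $k=\lfloor\log(S/N)\rfloor$, and let $n$ be the largest even integer with $c_1nk\le N$. Then $n=\Omega(N/\log S)$, which exceeds $n_0$ for large $N$. The refutation has size at most $N2^k\le S$. Since $c_02^k\ge c_0S/(2N)$, every refutation of depth at most $c_0S/(2N)$ has size at least $(4/3)^{\lfloor c_0n\rfloor}$. ∎

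### 2.4 Lifting and Supercritical Trade-offs for Monotone Circuits and Cutting Planes

A *monotone circuit* has variables and constants as leaves, and AND and OR gates of fan-in two. Its size is its number of nodes. In a *monotone real circuit*, a gate may compute any non-decreasing function $\mathbb R^2\to\mathbb R$, and the output must be Boolean.

A *semantic cutting planes* refutation starts from the clauses, written as linear inequalities, and ends with $0\ge1$. From two inequalities it may infer any linear inequality that they imply over $0/1$ assignments. Its size is its number of inequalities.

Both models are captured by triangle-DAGs [Sok17, HP18, GGKS20]. A *triangle* in $X\times Y$ is a set of the form $\{(x,y): a(x)<b(y)\}$ for real-valued functions $a$ and $b$. A *triangle-DAG* for a search problem on $X\times Y$ is a rooted DAG of fan-out at most two, with a triangle $T_v$ at each node $v$, such that:

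- the triangle at the root is $X\times Y$;
- the triangle at each inner node is contained in the union of the triangles at its children;
- each leaf $v$ carries an answer that is correct for all inputs in $T_v$.

We now define the search problem. Let $F$ be an unsatisfiable 3-CNF formula, and write each axiom as $C=\ell_{C,0}\lor\ell_{C,1}\lor\ell_{C,2}$, repeating literals if necessary. Let $I$ be the set of variables and axioms of $F$, which we call *items*. Items receive *labels* from $\Sigma=\{0,1,2\}$. A variable is read as true if its label is $1$ and as false otherwise. A label $j$ on an axiom $C$ selects the literal $\ell_{C,j}$.

An *incidence* is a pair $(z,C)$ such that the variable $z$ occurs in the axiom $C$. Labels for $z$ and $C$ *violate* the incidence if the selected literal is a literal over $z$ and is false.

Put $X=[m]^I$ and $Y=\Sigma^{I\times[m]}$. For $(x,y)\in X\times Y$, let $y[x]$ be the labelling $i\mapsto y_{i,x_i}$. The problem $\mathcal S_m(F)$ is to find an incidence violated by $y[x]$.

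The next two statements are proved in Section 7.

**Theorem 2.6 (Lifting for triangle-DAGs).** *There is a constant $A\ge1$ such that the following holds. Let $F$ be an unsatisfiable 3-CNF formula of size $M$, and let $w,m\ge1$ and $d\ge0$ be integers with $m\ge 6Aw\log(28Mm)$. Suppose that Adversary survives $6w(d+1)$ queries on $F$ against memory $9w$. Then every triangle-DAG for $\mathcal S_m(F)$ of depth at most $d$ has more than $2^{w-1}$ nodes.*

**Lemma 2.7.** *Let $F$ be a 3-CNF formula of size $M$ with a resolution refutation of size $s$ and width $W$, and let $m\ge1$. There are a monotone function $f$ of $Mm^2$ variables and a 3-CNF formula $F'$ of size $O(Mm^2)$ such that:*

- *(a) $f$ has a monotone circuit, and $F'$ has a resolution refutation, of size $O(Mm+sm^{W+1})$;*
- *(b) every monotone real circuit for $f$, and every semantic cutting planes refutation of $F'$, yields a triangle-DAG for $\mathcal S_m(F)$ of no greater size and depth.*

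**Theorem 2.8 (Monotone circuit and cutting planes trade-offs, general).** *For $n,k,q$ as in Theorem 2.3 there is an $m=O(n\log(nkq))$ for which the following holds. Some function of $O(nkqm^2)$ variables has a monotone circuit of size $O(nkq^km^{k+3})$, but every monotone real circuit for it of depth at most $q^k/n-1$ has size $2^{\Omega(n)}$. Likewise, some 3-CNF formula of size $O(nkqm^2)$ satisfies this upper bound in resolution and this lower bound in semantic cutting planes.*

*Proof.* Take $F=F_{n,k,q}$ and $w=\lfloor c_0n/9\rfloor$. The inequality for $m$ in Theorem 2.6 has a solution with $m=O(n\log(nkq))$. If $d\le q^k/n-1$, then $6w(d+1)\le c_0q^k$, and also $9w\le c_0n$. Now combine Theorem 2.3, Theorem 2.6 and Lemma 2.7. ∎

*Proof of Theorems 1.1 and 1.2.* We begin with part (2). Choose $0<\eta<\min\{\gamma,1/10\}$ so small that
$$\mu:=\frac{1-3\gamma-6\eta}{1-2\gamma}>\theta+4\eta .$$
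Write $S=N^\lambda$, so that $1/\eta\le\lambda\le N^\eta/\log N$. Let $n$ be the least even integer that is at least $N^{\gamma+\eta}$, and set
$$q=\lfloor N^{1-3\gamma-5\eta}\rfloor,\qquad k=\Bigl\lfloor\frac{\lambda-2}{1-2\gamma}\Bigr\rfloor .$$
For large $N$ we have $\frac{\lambda-3}{1-2\gamma}\le k\le N^\eta$, and Theorem 2.8 gives $m=O(n\log N)$. We check the four parameters.

- *Input size.* It is $O(nkqm^2)=O(N^{1-\eta}\log^2N)$, which is at most $N$. We add dummy variables to the function to reach exactly $N$.
- *Upper bound.* We have $qm\le N^{1-2\gamma}$ and $nkm^3=o(N^2)$. So the size is at most $N^{2+(1-2\gamma)k}\le S$.
- *Depth.* Since $q\ge N^{1-3\gamma-6\eta}$, we get $q^k/N\ge N^{\mu(\lambda-3)-1}\ge N^{(\mu-4\eta)\lambda}\ge S^\theta$. As $n\le N/2$, this gives $q^k/n-1\ge S^\theta$.
- *Lower bound.* It is $2^{\Omega(n)}\ge2^{N^\gamma}$.

For part (1), assume $\varepsilon<1$. Choose $\gamma>0$ so small that part (2) applies with $\theta=1-\varepsilon$, and let $\eta$ be the resulting constant. Put $\delta=\eta^2/4$ and $N'=\min\{N,\lfloor S^\eta\rfloor\}$. Then $N'\ge N^{\eta/2}$ and $(N')^{1/\eta}\le S\le2^{(N')^\eta}$. Applying part (2) with $N'$ in place of $N$ gives the lower bound $2^{(N')^\gamma}\ge2^{N^{2\delta}}$. We again add dummy variables to the function. ∎

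## 3 The Hill-Climbing Formula

### 3.1 The Graph and the Formula

We use the existence of cubic expanders [Bol88]. There is a constant $\phi>0$ such that for every large even $n$ there is a simple 3-regular graph $G=(V,E)$ on $n$ vertices in which every set $U$ of at most $n/2$ vertices has at least $\phi|U|$ outgoing edges. Fix such a graph. We write $\Gamma[v]$ for the set consisting of $v$ and its three neighbours.

A *potential* is a partial function $p:V\to\{0,\dots,q^k-1\}$. Let $p_1(v),\dots,p_k(v)$ be the base-$q$ digits of $p(v)$, with the most significant digit first.

**Definition 3.1 (Hill-climbing formula).** The formula $F_{n,k,q}$ has one block for each vertex $v$. This block contains the following variables, where $u$ ranges over the neighbours of $v$.

| Variable | Range | Intended to be true exactly when |
|---|---|---|
| $z_{v,i,a}$ | $i\in[k]$, $0\le a\le q$ | $p_i(v)\ge a$ |
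| $h_{v,u,i}$ | $i\in[k]$ | $p_i(u)>p_i(v)$ |
| $g_{v,u,i}$ | $i\in[k+1]$ | $(p_i(u),\dots,p_k(u))$ is lexicographically greater than $(p_i(v),\dots,p_k(v))$ |

For $i=k+1$ both tuples are empty, so the intended value is false. For all $v\in V$, neighbours $u$ of $v$, $i\in[k]$ and $0\le a<q$, the formula has these axioms:

- (A1) $g_{v,u_1,1}\lor g_{v,u_2,1}\lor g_{v,u_3,1}$, where $u_1,u_2,u_3$ are the neighbours of $v$;
- (A2) $\bar g_{v,u,i}\lor\bar z_{v,i,a}\lor z_{u,i,a}$;
- (A3) $\bar g_{v,u,i}\lor h_{v,u,i}\lor g_{v,u,i+1}$;
- (A4) $\bar h_{v,u,i}\lor\bar z_{v,i,a}\lor z_{u,i,a+1}$;
- (A5) the unit clauses $z_{v,i,0}$, $\bar z_{v,i,q}$ and $\bar g_{v,u,k+1}$.

This is a 3-CNF formula of size $\Theta(nkq)$, and each axiom touches at most two blocks. The following is immediate from the table.

**Observation 3.2.** *The intended values of the variables in block $v$ are determined by the restriction of $p$ to $\Gamma[v]$. Intended values never falsify (A2)–(A5). They satisfy (A1) at $v$ if and only if some neighbour $u$ of $v$ has $p(u)>p(v)$.*

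### 3.2 A Narrow Refutation

*Proof of Theorem 2.3(a).* For a vertex $v$ and a string $t\in\{0,\dots,q-1\}^j$ with $0\le j\le k$, define
$$C(v,t)=\bigvee_{i\le j}\bar z_{v,i,t_i}.$$
We process the strings $t$ of length $k$ in decreasing lexicographic order, and derive $C(v,t)$ for all $v$.

Having done so for $t$, we remove its trailing zeros one at a time by resolving with the axioms $z_{v,i,0}$. This gives $C(v,t')$ for every prefix $t'$ with $t=t'0\cdots0$. Each string of length less than $k$ arises exactly once in this way, so these steps cost at most $nq^k$ in total. For $t=0^k$ they produce the empty clause.

It remains to derive $C(v,t)$, assuming that all larger strings have been processed. Fix a neighbour $u$ of $v$. Abbreviate $g_i=g_{v,u,i}$ and $h_i=h_{v,u,i}$, and put
$$P_i=\bigvee_{j<i}\bar z_{u,j,t_j},\qquad Q_i=\bigvee_{j\ge i}\bar z_{v,j,t_j},\qquad D_i=\bar g_i\lor P_i\lor Q_i .$$
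The clause $D_{k+1}$ is a weakening of the axiom $\bar g_{k+1}$. For $i=k,\dots,1$, we derive $D_i$ from $D_{i+1}$ in five steps.

1. Obtain $P_i\lor\bar z_{u,i,t_i+1}$. If $t_i=q-1$, this is a weakening of an axiom (A5). Otherwise it equals $C(u,(t_1,\dots,t_{i-1},t_i+1))$, which was derived when we processed the larger string $(t_1,\dots,t_{i-1},t_i+1,0,\dots,0)$.
2. Resolve with (A4) to get $P_i\lor\bar h_i\lor\bar z_{v,i,t_i}$.
3. Resolve with (A3) to get $P_i\lor\bar g_i\lor g_{i+1}\lor\bar z_{v,i,t_i}$.
4. Resolve $D_{i+1}$ with (A2) over $z_{u,i,t_i}$ to get $\bar g_i\lor\bar g_{i+1}\lor P_i\lor Q_i$.
5. Resolve the results of steps 3 and 4 over $g_{i+1}$ to get $D_i$.

We end with $D_1=\bar g_{v,u,1}\lor C(v,t)$. Doing this for all three neighbours $u$, and resolving the three resulting clauses with (A1), yields $C(v,t)$.

All clauses have width at most $k+2$, and each inference involves only the blocks of $v$ and of one neighbour. Each pair $(v,t)$ costs $O(k)$ steps, so the total size is $O(nkq^k)$. ∎

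## 4 Lower Bound Proof for the Prover–Adversary Game

### 4.1 Preparations

Let $\Lambda=1+3/\phi$.

**Lemma 4.1.** *Let $B\subseteq V$ satisfy $\Lambda|B|<n/2$. Then $G-B$ has a unique component $K(B)$ with more than $n/2$ vertices, and $|V\setminus K(B)|\le\Lambda|B|$. If $B\subseteq B'$ and $\Lambda|B'|<n/2$, then $K(B')\subseteq K(B)$.*

*Proof.* A component $U$ of $G-B$ with $|U|\le n/2$ sends at least $\phi|U|$ edges into $B$. Such components therefore have at most $3|B|/\phi$ vertices in total. Together with $B$ they cover at most $\Lambda|B|<n/2$ vertices. The remaining vertices lie in components with more than $n/2$ vertices, and there can be only one of these.

For the last statement, $K(B')$ is connected in $G-B$ and has more than $n/2$ vertices. Hence it lies in $K(B)$. ∎

### 4.2 The Adversary Strategy

*Proof of Theorem 2.3(b).* Set $c_0=1/(17\Lambda)$ and $w=\lfloor c_0n\rfloor$, and take $n_0\ge9/c_0$ large enough for $G$ to exist. Note that $8w\Lambda<n/2$.

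Adversary maintains a set $B\subseteq V$, a potential $p$, and an integer clock $\tau$. Initially $B=\emptyset$, the potential is nowhere defined, and $\tau=0$. He keeps three invariants.

- (I1) The domain of $p$ is $V\setminus K(B)$, and all values of $p$ are less than $\tau$.
- (I2) Every $v\notin K(B)$ has a neighbour $u$ such that $u\in K(B)$ or $p(u)>p(v)$.
- (I3) If the record touches block $v$, then $\Gamma[v]\subseteq B$, and the recorded values in this block are the intended values under $p$.

He divides the queries into *phases* of $w$ consecutive queries, and uses two operations.

**Release.** Just before answering the first query of a phase, he replaces $B$ by the union of the sets $\Gamma[v]$ over all blocks $v$ touched by the record. By (I3) this can only shrink $B$, and so it can only enlarge $K(B)$. He erases $p$ on the new set $K(B)$. The clock is unchanged.

**Extend.** To answer a query in block $v$, he sets $B'=B\cup\Gamma[v]$ and $R=K(B)\setminus K(B')$. He lists $R$ in order of non-increasing distance from $K(B')$, where distances are measured in the connected subgraph induced by $K(B)$. He gives these vertices the potentials $\tau,\tau+1,\dots,\tau+|R|-1$ in this order. He then adds $|R|$ to $\tau$ and replaces $B$ by $B'$. Now $p$ is defined on $\Gamma[v]$, and he answers with the intended value.

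*The operations are well defined.* After a Release we have $|B|\le4w$, and each query adds at most four vertices. Hence $|B|\le8w$ at all times, and Lemma 4.1 applies.

Within a phase, $K(B)$ only shrinks, and the clock advances by the number of vertices that leave it. The advance since the start of the phase is therefore at most $\Lambda|B|$, for the current set $B$. After $r\le w$ queries this gives $\tau\le4\Lambda r$. After $r>w$ queries it gives
$$\tau\le\lceil r/w\rceil\cdot8\Lambda w\le16\Lambda r .$$
So $\tau\le q^k$ throughout the first $c_0q^k$ queries, and all assigned potentials are in range.

*The invariants are preserved.* For (I1) and (I3) this is clear from the construction, since $p$ never changes at a vertex while that vertex stays in $B$.

A Release preserves (I2), because a witnessing neighbour either keeps its potential or lies in the enlarged set $K(B)$.

Now consider an Extend. A vertex of $R$ has a neighbour in $K(B)$ that is strictly closer to $K(B')$. This neighbour either lies in $K(B')$ or comes later in the list, in which case it has higher potential. A vertex that already had a potential keeps its witness. Indeed, if that witness lies in $R$, it receives a value that is at least the old clock, and by (I1) this exceeds all old potentials.

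*No axiom is falsified.* By (I3) and Observation 3.2, the record cannot falsify (A2)–(A5). Suppose it assigns the variables of (A1) at $v$. Then $\Gamma[v]\subseteq B$, so neither $v$ nor any of its neighbours is in $K(B)$. By (I2), some neighbour has higher potential than $v$, and the axiom is satisfied. ∎

## 5 Lifting Theorem for Treelike Resolution

*Proof of Lemma 2.4.* Replace each variable $z$ by $z'\oplus z''$, where $z'$ and $z''$ are two new *copies* of $z$. Expand each clause into the CNF that excludes its falsifying assignments one by one. An axiom becomes at most eight clauses of width at most six. Let $F^\oplus$ be the result.

(a) An inference in a refutation of width $w$ involves at most $w+1$ variables. The translation of its conclusion is implied by the translations of its premises, and these together involve at most $2w+2$ variables. By the implicational completeness of resolution, the derivation can be carried out within those variables.

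(b) Take a treelike refutation of $F^\oplus$ of size $s$ and width at most $W$. Prover walks from its root to a leaf while playing the game on $F$. Her record $\pi$ assigns exactly those variables that have a copy in the current clause. She also keeps an assignment $\xi$ to both copies of each of these variables, such that $\xi$ falsifies the current clause and $\xi(z')\oplus\xi(z'')=\pi(z)$.

Suppose the current clause was obtained by resolving over a copy of $z$. There are two cases.

- If $z$ is in the record, she moves to the premise falsified by $\xi$.
- Otherwise she moves to the premise with the smaller subtree, and sets the resolved copy so as to falsify that premise. She then queries $z$ and sets the other copy to match the answer.

After each move, including a move across a weakening step, she erases the variables that are no longer needed. Her memory is at most $W+1$. Every query at least halves the size of the current subtree, so she makes at most $\log s$ queries. At a leaf, $\pi$ falsifies an axiom of $F$. Hence $\log s>r$. ∎

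## 6 Lifting Theorem for Resolution

*Proof of Lemma 2.5.* Introduce a selector variable $\mathsf s_v$ for each block $v$, and two copies $z^{(0)},z^{(1)}$ of each variable $z$. Let $D$ be a clause, and let $\beta$ assign a bit to each block that $D$ touches. Form $D^\beta$ by replacing each variable $z$ in block $v$ by $z^{(\beta_v)}$, and adding the literal "$\mathsf s_v\ne\beta_v$" for each touched block $v$. The formula $F^{\rm sel}$ consists of all clauses $C^\beta$ for axioms $C$ of $F$. It is a 5-CNF formula with at most four clauses per axiom.

(a) We derive all clauses $D^\beta$ for every clause $D$ of the given refutation. For each inference, we copy it once for each assignment $\beta$ to the at most two blocks involved. We then resolve over the selectors of any blocks that the conclusion does not touch. This takes $O(1)$ steps per inference.

(b) Choose a random restriction as follows. Independently for each block $v$, set $\mathsf s_v$ uniformly at random, and set all unselected copies in that block uniformly at random. The restricted formula is $F$, up to renaming.

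If a clause contains a copy from block $v$, then the choices made for that block satisfy the clause with probability at least $1/4$. A clause containing copies from at least $w$ blocks thus remains unsatisfied with probability at most $(3/4)^w$.

Suppose a refutation has size less than $(4/3)^w$. By a union bound, some restriction satisfies all such clauses in it. The restricted refutation is a refutation of $F$ of no greater depth, and each of its clauses touches at most $w-1$ blocks. By Fact 2.2, its depth exceeds $r$. ∎

## 7 Lifting Theorem for Cutting Planes and Circuits via Triangle DAGs

### 7.1 Set Up: Dense Sets and the Hitting Lemma

Fix $F,M,w,m,d$ as in Theorem 2.6. Note that $|I|\le2M$, and put
$$\zeta=(14Mm)^{-w}.$$
We call the elements of $X$ *rows* and the elements of $Y$ *columns*. A *pointer* is a partial map $\alpha:I\to[m]$, and $|\alpha|$ is the size of its domain. We write $y[\alpha]$ for the labelling $i\mapsto y_{i,\alpha(i)}$ of $\operatorname{dom}\alpha$.

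**Definition 7.1.** A nonempty set $Z\subseteq X$ is *$\alpha$-dense* if all its rows extend $\alpha$ and, for every pointer $\beta$ whose domain is disjoint from that of $\alpha$, at most a $(2/m)^{|\beta|}$ fraction of its rows extend $\beta$. A set is *$\alpha$-predense* if it has an $\alpha$-dense subset.

The following is the usual density-restoring argument [GLM+16].

**Lemma 7.2.** *Every $Z\subseteq X$ of density at least $2^{-w}$ is $\alpha$-predense for some $\alpha$ with $|\alpha|\le w$. Every $Z\subseteq X$ of density at least $1/2$ is $\emptyset$-dense.*

*Proof.* Let $Z_\alpha$ be the set of rows of $Z$ that extend $\alpha$, and choose $\alpha$ to maximize $(m/2)^{|\alpha|}|Z_\alpha|$. By maximality, $Z_\alpha$ is $\alpha$-dense. Comparing with the empty pointer gives $|Z|\le(m/2)^{|\alpha|}|Z_\alpha|\le2^{-|\alpha|}|X|$, so $|\alpha|\le w$.

If $Z$ has density at least $1/2$, the fraction of its rows that extend a nonempty pointer $\beta$ is at most $2m^{-|\beta|}\le(2/m)^{|\beta|}$. ∎

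The next lemma takes the place of the full image lemmas of [LMM+22, dRFJNP25]. It is proved in Appendix A.

**Hitting Lemma.** *Let $Z\subseteq X$ be $\alpha$-dense. Let $Y'\subseteq Y$ have density greater than $\zeta$, and suppose that $y[\alpha]=\rho$ for all $y\in Y'$. For each $x\in Z$, let $\rho_x$ be a labelling of at most $2w$ items that agrees with $\rho$ wherever both are defined. Then there are $x\in Z$ and $y\in Y'$ such that $y[x]$ extends $\rho_x$.*

### 7.2 Proof of the Lifting Theorem

*Proof of Theorem 2.6.* Suppose that a triangle-DAG for $\mathcal S_m(F)$ has depth at most $d$ and $s\le2^{w-1}$ nodes. Number the nodes $1,\dots,s$ so that children precede parents and the root is $s$. Write $T_v=\{(x,y):a_v(x)<b_v(y)\}$. In this proof, all pointers $\alpha$ satisfy $|\alpha|\le w$.

**Removing rows.** We define sets $X=X_1\supseteq X_2\supseteq\cdots$. Given $X_v$, let $t_{v,\alpha}$ be the least real $t$ such that $\{x\in X_v:a_v(x)\le t\}$ is $\alpha$-predense, or $+\infty$ if there is no such $t$. Call a row $x\in X_v$ *secured at $v$* if it extends some pointer $\alpha$ with $a_v(x)\ge t_{v,\alpha}$. Let $X_{v+1}$ be the set of rows secured at $v$.

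We claim that $X_v\setminus X_{v+1}$ has density less than $2^{-w}$. Otherwise, by Lemma 7.2, it contains an $\alpha$-dense set $Z$ for some $\alpha$. A row $x\in Z$ that maximizes $a_v$ then satisfies $a_v(x)\ge t_{v,\alpha}$. So $x$ is secured at $v$, a contradiction.

It follows that $X_s$ has density at least $1/2$.

**Removing columns.** For a node $v$, a pointer $\alpha$, and a labelling $\rho$ of $\operatorname{dom}\alpha$, define
$$Y_{v,\alpha,\rho}=\{y\in Y: b_v(y)>t_{v,\alpha}\text{ and }y[\alpha]=\rho\}.$$
There are at most $s(1+3|I|m)^w\le s(7Mm)^w$ such triples.

Start with $Y^*=Y$. As long as some intersection $Y^*\cap Y_{v,\alpha,\rho}$ is nonempty and has density at most $\zeta$ in $Y$, delete it from $Y^*$. Each triple causes at most one deletion, so the deleted columns have total density at most $s(7Mm)^w\zeta\le1/2$. In particular, the final set $Y^*$ is nonempty.

Call a triple $(v,\alpha,\rho)$ *live* if $Y'=Y^*\cap Y_{v,\alpha,\rho}$ is nonempty. In that case $Y'$ has density greater than $\zeta$, and $t_{v,\alpha}$ is finite. Hence there is an $\alpha$-dense set $Z\subseteq X_v$ on which $a_v\le t_{v,\alpha}$, and so
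$$Z\times Y'\subseteq T_v. \tag{7.1}$$

The triple $(s,\emptyset,\emptyset)$ is live. Indeed, $X_s$ is $\emptyset$-dense by Lemma 7.2, so $t_{s,\emptyset}=a_s(x)$ for some row $x$. Since $T_s=X\times Y$, we get $Y_{s,\emptyset,\emptyset}=Y$.

**From records to labellings.** For a set $J$ of items, let $J^*$ be the set of variables that belong to $J$ or occur in an axiom belonging to $J$. Then $|J^*|\le3|J|$.

A record $\pi$ that falsifies no axiom defines a partial labelling $\hat\pi$. Each assigned variable is labelled by its value. Each axiom whose variables are all assigned is labelled by the index of its first true literal. The labelling $\hat\pi$ violates no incidence, and extending $\pi$ extends $\hat\pi$. If $\pi$ assigns $J^*$, then $\hat\pi$ labels all of $J$, and these labels depend only on the values of $\pi$ on $J^*$.

**Walking down the DAG.** Fix a surviving strategy for Adversary. We walk down from the root. After $j$ steps we hold a live triple $(v,\alpha,\rho)$, together with a play of at most $6wj$ queries. The current record $\pi$ of this play has domain $(\operatorname{dom}\alpha)^*$, and $\hat\pi$ extends $\rho$. For $j=0$ we take $(s,\emptyset,\emptyset)$ and the empty play.

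Let $Z$ and $Y'$ be as in (7.1). For any set $J$ of at most $2w$ items, consider continuing the play by querying the unassigned variables of $J^*$ in a fixed order. This uses memory at most $9w$. Since $j\le d$, the total number of queries is at most $6w(d+1)$. So the resulting record falsifies no axiom, and it defines a labelling $\rho^J$ of $J$ that agrees with $\rho$ and violates no incidence.

*Case 1: $v$ is a leaf,* with answer $(z,C)$. Apply the Hitting Lemma with $\rho_x=\rho^{\{z,C\}}$ for all $x\in Z$. By (7.1), we get a pair $(x,y)\in T_v$ for which $y[x]$ does not violate $(z,C)$. This contradicts the correctness of the leaf.

*Case 2: $v$ has children $v_0$ and $v_1$,* possibly equal. Every $x\in Z$ lies in $X_v$, and is therefore secured at both children. Choose pointers $\alpha_0(x)$ and $\alpha_1(x)$, both extended by $x$, such that
$$a_{v_i}(x)\ge t_{v_i,\alpha_i(x)}\qquad(i=0,1).$$
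Let $J(x)$ be the union of their domains, and apply the Hitting Lemma with $\rho_x=\rho^{J(x)}$. We get a pair $(x,y)\in Z\times Y'$ such that $y[x]$ extends $\rho^{J(x)}$.

By (7.1), this pair lies in $T_{v_i}$ for some $i$. Write $\alpha'=\alpha_i(x)$. Then
$$b_{v_i}(y)>a_{v_i}(x)\ge t_{v_i,\alpha'} .$$
As $y\in Y^*$, the triple $(v_i,\alpha',y[\alpha'])$ is live. Moreover, $y[\alpha']$ is the restriction of $\rho^{J(x)}$ to $\operatorname{dom}\alpha'$. We continue the play with the queries for $J(x)$, and then erase everything outside $(\operatorname{dom}\alpha')^*$. This restores the invariant at $v_i$.

The walk reaches a leaf within $d$ steps, and Case 1 then gives a contradiction. ∎

### 7.3 The Function and the Lifted Formula

*Proof of Lemma 2.7.* These constructions are variants of the standard ones; see [GGKS20].

**The function.** There is an input $e_{z,a,C,b}$ for each incidence $(z,C)$ and all $a,b\in[m]$. We define two kinds of assignments to these inputs.

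- For $x\in X$, the assignment $\mathrm{yes}(x)$ sets $e_{z,a,C,b}=1$ exactly when $x_z=a$ and $x_C=b$.
- For $y\in Y$, the assignment $\mathrm{no}(y)$ sets $e_{z,a,C,b}=0$ exactly when the labels $y_{z,a}$ and $y_{C,b}$ violate $(z,C)$.

For each clause $D$ of the refutation, and each pointer $\alpha$ defined exactly on the variables of $D$, we build a gate $H_{D,\alpha}$ with two properties:

- (i) it accepts $\mathrm{yes}(x)$ whenever $x$ extends $\alpha$;
- (ii) it rejects $\mathrm{no}(y)$ whenever $y[\alpha]$ falsifies $D$.

For an axiom $C$, let
$$H_{C,\alpha}=\bigvee_{b\in[m]}\ \bigwedge_{z\text{ in }C}e_{z,\alpha(z),C,b}.$$
Property (i) is witnessed by $b=x_C$. Property (ii) holds because, for every $b$, the literal selected by $y_{C,b}$ is false.

If $D$ is obtained from $D_0$ and $D_1$ by resolving over $z$, let
$$H_{D,\alpha}=\bigvee_{a\in[m]}\bigl(H_{D_0,\alpha\cup\{z\mapsto a\}}\land H_{D_1,\alpha\cup\{z\mapsto a\}}\bigr),$$
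where each pointer is restricted to the variables of its clause. Property (i) is witnessed by $a=x_z$. Property (ii) holds because, for every $a$, the label $y_{z,a}$ makes one of the premises false. For a weakening step we reuse the gate of the premise.

Let $f$ be the function computed at the empty clause. This circuit has size $O(sm^{W+1})$. It accepts every $\mathrm{yes}(x)$ and rejects every $\mathrm{no}(y)$.

Now take any monotone real circuit for $f$. Assign to each node $H$ the triangle
$$\{(x,y):H(\mathrm{no}(y))<H(\mathrm{yes}(x))\}.$$
At the output this is $X\times Y$. By monotonicity, the triangle of a gate is covered by the triangles of its two inputs. On the triangle of an input $e_{z,a,C,b}$, the labelling $y[x]$ violates $(z,C)$. Constants have empty triangles and can carry any answer. So we have a triangle-DAG for $\mathcal S_m(F)$.

**The formula.** The variables of $F'$ are the inputs $e_{z,a,C,b}$ together with new variables $\mathsf x_{i,a}$, $\mathsf r_{i,a}$, $\mathsf y_{z,a}$ and $\mathsf y_{C,b,j}$. For a literal $\ell$ over $z$, let $\ell[a]$ be the literal over $\mathsf y_{z,a}$ with the same sign. The clauses, for all $a,b\in[m]$, are:

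- (L1) $\bar{\mathsf r}_{i,0}$, $\ \mathsf r_{i,m}$, and $\mathsf r_{i,a-1}\lor\mathsf x_{i,a}\lor\bar{\mathsf r}_{i,a}$, for each item $i$;
- (L2) $\bar{\mathsf x}_{z,a}\lor\bar{\mathsf x}_{C,b}\lor e_{z,a,C,b}$, for each incidence $(z,C)$;
- (L3) $\mathsf y_{C,b,0}\lor\mathsf y_{C,b,1}\lor\mathsf y_{C,b,2}$, for each axiom $C$;
- (L4) $\bar e_{z,a,C,b}\lor\bar{\mathsf y}_{C,b,j}\lor\ell_{C,j}[a]$, for each axiom $C$ and $j\in\Sigma$, where $z$ is the variable of $\ell_{C,j}$.

This is a 3-CNF formula of size $O(Mm^2)$.

To refute it, we first derive $\bigvee_a\mathsf x_{i,a}$ from (L1) for every item $i$, in $O(Mm)$ steps. Then, for each $D$ and $\alpha$ as above, we derive the clause $D^\alpha$ obtained from $D$ by replacing each literal $\ell$ over a variable $z$ by $\bar{\mathsf x}_{z,\alpha(z)}\lor\ell[\alpha(z)]$.

- For an axiom $C$, the clauses (L2)–(L4) give $C^\alpha\lor\bar{\mathsf x}_{C,b}$ in $O(1)$ steps for each $b$. We resolve these clauses with $\bigvee_b\mathsf x_{C,b}$.
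- For a resolvent $D$ over $z$, resolving the translated premises over $\mathsf y_{z,a}$ gives $D^\alpha\lor\bar{\mathsf x}_{z,a}$ for each $a$. We resolve these clauses with $\bigvee_a\mathsf x_{z,a}$.
- A weakening step translates to a weakening step.

The total size is $O(Mm+sm^{W+1})$.

Finally, each pair $(x,y)\in X\times Y$ defines an assignment to $F'$. The $e$-variables are set according to $\mathrm{yes}(x)$. The variables $\mathsf x_{i,a}$, $\mathsf r_{i,a}$, $\mathsf y_{z,a}$ and $\mathsf y_{C,b,j}$ indicate, respectively, that $x_i=a$, that $x_i\le a$, that $y_{z,a}=1$, and that $y_{C,b}=j$.

Every variable depends only on $x$ or only on $y$, so the pairs that falsify a given linear inequality form a triangle. The clauses (L1)–(L3) are never falsified. If a clause (L4) is falsified, then $y[x]$ violates its incidence $(z,C)$. Replacing each line of a semantic cutting planes refutation by its triangle of falsifying pairs therefore gives a triangle-DAG for $\mathcal S_m(F)$. ∎

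## 8 Concluding Remarks

**Sharper Trade-offs for Circuits.** In Theorem 1.1, the size exponent $\gamma$ tends to $0$ as the depth exponent $\theta$ tends to $1$. Theorem 1.3 has no such loss. The difference comes from the factor $m^k$ paid for the gadget. Is there a fixed $\gamma>0$ for which depth $S/N^{O(1)}$ forces monotone circuit size $2^{N^\gamma}$, for arbitrarily large polynomials $S$?

**The Weisfeiler–Leman Algorithm.** Lower bounds on its iteration number are usually derived from parity constraints, and our formula does not have this form. Are there $n$-vertex graphs that are distinguished in dimension $k$, but need $n^{\Omega(k)}$ iterations even in dimension $n^{\Omega(1)}$?

**Tseitin Formulas.** Our results do not settle the question, discussed in [FGI+21, dRFJNP25], of whether small cutting planes refutations of Tseitin formulas must have supercritical depth.

## References

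- [AD08] A. Atserias and V. Dalmau. A combinatorial characterization of resolution width. *J. Comput. Syst. Sci.*, 2008.
- [BBI16] P. Beame, C. Beck, and R. Impagliazzo. Time-space trade-offs in resolution: Superpolynomial lower bounds for superlinear space. *SIAM J. Comput.*, 2016.
- [Bel23] T. Bell. The Park–Pham theorem with optimal convergence rate. *Electron. J. Combin.*, 2023. arXiv:2210.03691.
- [Ber12] C. Berkholz. On the complexity of finding narrow proofs. *FOCS*, 2012.
- [BLV24] C. Berkholz, M. Lichter, and H. Vinall-Smeeth. Supercritical size-width tree-like resolution trade-offs for graph isomorphism. arXiv:2407.17947.
- [Bol88] B. Bollobás. The isoperimetric number of random regular graphs. *European J. Combin.*, 1988.
- [BT26] S. Buss and N. Thapen. A simple supercritical tradeoff between size and height in resolution. *Inf. Process. Lett.*, 2026.
- [dRFJNP25] S. F. de Rezende, N. Fleming, D. A. Janett, J. Nordström, and S. Pang. Truly supercritical trade-offs for resolution, cutting planes, monotone circuits, and Weisfeiler–Leman. *STOC*, 2025. arXiv:2411.14267.
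- [dRGN+21] S. F. de Rezende, M. Göös, J. Nordström, T. Pitassi, R. Robere, and D. Sokolov. Automating algebraic proof systems is NP-hard. *STOC*, 2021.
- [dRV25] S. F. de Rezende and M. Vinyals. Lifting with colourful sunflowers. *CCC*, 2025.
- [FGI+21] N. Fleming, M. Göös, R. Impagliazzo, T. Pitassi, R. Robere, L.-Y. Tan, and A. Wigderson. On the power and limitations of branch and cut. *CCC*, 2021.
- [FPR22] N. Fleming, T. Pitassi, and R. Robere. Extremely deep proofs. *ITCS*, 2022.
- [GGKS20] A. Garg, M. Göös, P. Kamath, and D. Sokolov. Monotone circuit lower bounds from resolution. *Theory of Computing*, 2020.
- [GL10] N. Galesi and M. Lauria. Optimality of size-degree tradeoffs for polynomial calculus. *ACM Trans. Comput. Log.*, 2010.
- [GLM+16] M. Göös, S. Lovett, R. Meka, T. Watson, and D. Zuckerman. Rectangles are nonnegative juntas. *SIAM J. Comput.*, 2016.
- [GMRS25] M. Göös, G. Maystre, K. Risse, and D. Sokolov. Supercritical tradeoffs for monotone circuits. *STOC*, 2025. arXiv:2411.14268.
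- [HP18] P. Hrubeš and P. Pudlák. A note on monotone real circuits. *Inf. Process. Lett.*, 2018.
- [LMM+22] S. Lovett, R. Meka, I. Mertz, T. Pitassi, and J. Zhang. Lifting with sunflowers. *ITCS*, 2022.
- [LTT89] D. C. Llewellyn, C. Tovey, and M. Trick. Local optimization on graphs. *Discrete Appl. Math.*, 1989.
- [PP24] J. Park and H. T. Pham. A proof of the Kahn–Kalai conjecture. *J. Amer. Math. Soc.*, 2024.
- [Pud00] P. Pudlák. Proofs as games. *Amer. Math. Monthly*, 2000.
- [Raz16] A. Razborov. A new kind of tradeoffs in propositional proof complexity. *J. ACM*, 2016.
- [Sok17] D. Sokolov. Dag-like communication and its applications. *CSR*, 2017.
- [Urq11] A. Urquhart. The depth of resolution proofs. *Studia Logica*, 2011.

## A Proof of the Hitting Lemma

We use Bell's quantitative form of the Park–Pham theorem [PP24]. It supplies the constant $A$ in Theorem 2.6. Say that a family of sets $\mathcal G$ *undercovers* a family $\mathcal H$ if every member of $\mathcal H$ contains a member of $\mathcal G$.

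**Theorem A.1 ([Bel23, Theorem 3]).** *There is an absolute constant $A\ge1$ such that the following holds. Let $\mathcal H$ be a family of subsets of a finite set $\Omega$, each of size at most $\ell$, and let $\kappa,\zeta\in(0,1)$. Suppose that $\sum_{R\in\mathcal G}\kappa^{|R|}>1/2$ for every family $\mathcal G$ that undercovers $\mathcal H$. If $A\kappa\log(\ell/\zeta)\le p\le1$, then a random subset of $\Omega$ that includes each element independently with probability $p$ contains a member of $\mathcal H$ with probability greater than $1-\zeta$.*

*Proof of the Hitting Lemma.* Let $\Omega=I\times[m]\times\Sigma$, and identify each column $y$ with its graph, which is a subset of $\Omega$. For $x\in Z$, put
$$E_x=\{(i,x_i,\rho_x(i)) : i\in\operatorname{dom}\rho_x\setminus\operatorname{dom}\alpha\}.$$
It suffices to find $x\in Z$ and $y\in Y'$ with $E_x\subseteq y$. In that case $y[x]$ agrees with $\rho_x$ outside $\operatorname{dom}\alpha$. On $\operatorname{dom}\alpha$ it equals $\rho$, which also agrees with $\rho_x$. We may assume that no $E_x$ is empty, since otherwise we are done.

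Let $\mathcal H=\{E_x:x\in Z\}$. If a set $R$ is contained in some $E_x$, then the first two coordinates of its elements form a pointer $\beta$ with $|\beta|=|R|$ and domain disjoint from $\operatorname{dom}\alpha$. Every row $x'\in Z$ with $R\subseteq E_{x'}$ extends $\beta$. Since $Z$ is $\alpha$-dense, we conclude that for every $R\subseteq\Omega$,
$$\Pr_{x\in Z}[R\subseteq E_x]\le(2/m)^{|R|}.$$
By a union bound, every family $\mathcal G$ that undercovers $\mathcal H$ satisfies $\sum_{R\in\mathcal G}(2/m)^{|R|}\ge1$. The assumption on $m$ gives
$$A\cdot\frac2m\cdot\log\frac{2w}{\zeta}\le\frac{2Aw\log(28Mm)}{m}\le\frac13 .$$
So Theorem A.1 applies with $\kappa=2/m$, $\ell=2w$ and $p=1/3$. A random subset of $\Omega$ with inclusion probability $1/3$ contains some $E_x$ with probability greater than $1-\zeta$.

We now turn this random subset into a uniformly random column. Go through the *cells* $\{(i,a)\}\times\Sigma$ one at a time, and replace the contents of each cell by a single uniformly random element of that cell. We claim that no such replacement decreases the probability of containing some $E_x$.

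To see this, condition on the contents of all other cells. If they already contain some $E_x$, nothing changes. Otherwise, since each $E_x$ has at most one element in the current cell, there is a set $\Sigma'\subseteq\Sigma$ such that success occurs exactly when the cell contains a label from $\Sigma'$. Before the replacement this has probability $1-(2/3)^{|\Sigma'|}$. Afterwards it has probability $|\Sigma'|/3$, which is at least as large.

Hence a uniformly random column contains some $E_x$ with probability greater than $1-\zeta$. Since $Y'$ has density greater than $\zeta$, one such column lies in $Y'$. ∎
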